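\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{application}[theorem]{Application}
\newtheorem*{intromodule}{Theorem \ref{Tmodule}}
\newtheorem*{intronewton}{Theorem \ref{Tnewton}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\def\DD{\mathbb D}
\def\PP{\mathbb P}
\def\Aa{\mathbb A}
\def\ff{\mathbb F}
\def\mm{\mathfrak m}
\def\hh{\mathfrak h}
\def\spl{\mathfrak{sp}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\sL{\mathsf L}
\def\bG{\mathbf G}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\herm}[1]{\langle\!\langle #1\rangle\!\rangle}
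\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Newton polygons of random hyperelliptic curves]{Newton polygons and Dieudonn\'e modules of random hyperelliptic curves over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any finite field of characteristic $p\ge5$. We prove that the local-local part of the $p$-divisible group of a random hyperelliptic Jacobian has a limiting distribution as the genus grows. Given that the $a$-number is $a\le p$, its Dieudonn\'e module is distributed like the cokernel of a Haar random Hermitian $a\times a$ matrix over the maximal ideal of the Dieudonn\'e ring. It follows that every symmetric Newton polygon, completed by ordinary slopes, has a positive limiting density. In particular it occurs over the prime field in every sufficiently large genus.
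\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with $q$ elements and characteristic $p$, and consider a smooth projective curve $C/k$ of genus $g$. The $p$-divisible group of the Jacobian of $C$ is the product of an \'etale part, a multiplicative part and a local-local part. The last factor measures the failure of $C$ to be ordinary. Together with $g$, it determines the $p$-rank, the $a$-number, the Ekedahl--Oort type and the Newton polygon of $C$.

Achter and Pries \cite{AP08,AP11} computed the monodromy of the $p$-rank strata of the moduli spaces of curves and of hyperelliptic curves, and deduced statistics for curves of given $p$-rank. Such deductions require $q$ to be large in terms of $g$. Cais, Ellenberg and Zureick-Brown \cite{CEZB} asked how the $p$-divisible group is distributed in the opposite regime, where $q$ is fixed and $g\to\infty$. They proposed a model, and found that numerical data for hyperelliptic curves in odd characteristic disagree with it. In this paper we find the limiting distribution of the whole local-local part for hyperelliptic curves, over every finite field of characteristic at least $5$.

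Here is the precise setting. Let $f\in k[x]$ be chosen uniformly among squarefree polynomials of degree $n$ with a given leading coefficient, and let $C_f$ be the curve $y^2=f(x)$. Averaging over $n\in\{2g+1,2g+2\}$ and over leading coefficients amounts to counting hyperelliptic curves of genus $g$ with weight $1/|\Aut C|$. Let $\DD=W(k)[[F,V]]$ be the completed Dieudonn\'e ring, with maximal ideal $\mm=(F,V)$. Let $M_f$ be the Dieudonn\'e module of the local-local part; the $a$-number is $\dim M_f/\mm M_f$. The ring $\DD$ has an anti-involution $*$ which fixes $W(k)$ and exchanges $F$ and $V$. A matrix $\Phi$ is \emph{Hermitian} if $\Phi_{ji}=\Phi_{ij}^*$.

\begin{intromodule}
Suppose $p\ge5$, let $q$ be any power of $p$, and let $n\to\infty$.
\begin{enumerate}
\item[(a)] For every $N$, the distribution of $M_f/(F^N,V^N)M_f$ converges to a probability distribution.
\item[(b)] Each $a$-number $a$ has a limiting probability $\delta_a>0$, given by \eqref{Edelta}. In particular
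\[
\delta_0=\prod_{i=1}^{(p-1)/2}(1-q^{1-2i}),\qquad \delta_1=\delta_0\,\frac{1-q^{1-p}}{q-1}.
\]
\item[(c)] Let $\Phi$ be a Haar random Hermitian $a\times a$ matrix with entries in $\mm$. If $a\le p$, the limit in {\rm(a)}, conditioned on $a$-number $a$, is the distribution of $\DD^a/\DD^a\Phi$ modulo $(F^N,V^N)$. If $a>p$, it is at most a constant multiple of that distribution, with a constant independent of $N$.
\end{enumerate}
\end{intromodule}

For a symmetric Newton polygon $\xi$ of height $2r$ with no slope $0$ or $1$, put $c(\xi)=\sum_{i=1}^r\lceil\xi(i)\rceil$. This is the codimension of the corresponding Newton stratum in the moduli space of principally polarized abelian varieties. Let $b(\xi)$ be the number of distinct slopes of $\xi$ which are less than $1/2$.

\begin{intronewton}
Suppose $p\ge5$. The probability that $M_f$ has Newton polygon $\xi$ tends to a positive limit, and these limits sum to $1$. If $r\ge1$, the probability that $M_f$ has Newton polygon $\xi$ and $a$-number $1$ tends to
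\[
\delta_0\,(1-q^{1-p})\,(1-q^{-1})^{b(\xi)}\,q^{-c(\xi)}.
\]
\end{intronewton}

\paragraph{Applications:} For every $p\ge5$:
\begin{description}
\item{(i)} for each $j$, the local-local part of the $p^j$-torsion of a random hyperelliptic Jacobian over $k$ has a limiting distribution, and so does its Ekedahl--Oort type (\ref{Atorsion});
\item{(ii)} every symmetric Newton polygon, with enough ordinary slopes added, occurs for a smooth hyperelliptic curve defined over $\ff_p$ (\ref{Aprime}).
\end{description}
For example, slopes $5/11$ and $6/11$, each with multiplicity $11$, occur with $a$-number $1$ and ordinary complement with density $\delta_0(1-q^{1-p})(1-q^{-1})q^{-35}$.

The closest earlier work is that of Garton, Thunder and Weir \cite{GTW}. In characteristic $3$ they express the $a$-number through successive minima of a rank two lattice, and compute its distribution for cubefree $f$. Their lattice is the prototype of the symplectic bundle used below. Sankar \cite{Sankar} studies the proportion of ordinary curves among Artin--Schreier curves, and among superelliptic curves in characteristic $2$. These results concern the Cartier operator, whereas the Newton polygon depends on the Dieudonn\'e module modulo high powers of $p$. The large genus theorems of \cite{EVW,KPS} are based on torsion prime to $p$. Existence results for Newton polygons by degeneration, such as \cite{Pries}, produce curves over $\overline\ff_p$ and do not control the field of definition.

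The proof rests on a result of independent interest, Theorem \ref{Tequi}. The module $M_f/(F^N,V^N)M_f$ is the cohomology of a sheaf $\cB_f$ on $\PP^1$ built from Witt vectors. We show that all these sheaves, whatever the genus, are twisted forms of a single sheaf. Its automorphism group is a unipotent extension of $\Sp_{p-1}$. Theorem \ref{Tequi} says that each form appears with probability inversely proportional to its number of automorphisms.

Multiplying $f$ by a prime $\pi$ changes $\cB_f$ by a Hecke modification at $\pi$. The use of such multiplicative structure goes back to Hooley \cite{Hooley}, and is familiar for Selmer groups \cite{KMR}. A \emph{random} modification equidistributes, by an extension of the method of \cite{COU} (Section \ref{Smod}). The difficulty is that our modification is determined by $f$ and $\pi$. Suppose it were atypical for many pairs $(f,\pi)$. Polynomial interpolation, as in \cite{Sudan,Walsh}, would then place many isomorphisms $\cB_{f^*}\to\cB_f$ on one hypersurface (Section \ref{Sequi}). We exclude this by a big monodromy statement: these isomorphisms generate a Zariski dense group (Section \ref{Sdense}).

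The method does not cover $p=3$, gives no information on the Galois action on the \'etale part, and does not apply to the family of all curves. Section \ref{Squestions} records these questions.

\section{Background}

Throughout, $p\ge5$, $m=(p-1)/2$, $K=k(x)$, and $\sigma$ is the Frobenius of $W=W(k)$. A \emph{prime} is a monic irreducible polynomial $\pi$; it has completed local ring $O_\pi\subset K_\pi$ and residue field of size $|\pi|$. Fix $N\ge2$ and put $\DD_N=\DD/(F^N,V^N)$. Implied constants depend only on $q$, $N$ and quantities declared to be fixed, and $n$ is always large.

\subsection{Witt vectors modulo Frobenius}

For a smooth curve $Y$, let $\cB_Y=W_N\cO_Y/F^NW_N\cO_Y$, an \'etale sheaf of $\DD_N$-modules. Write $\cB=\cB_{\PP^1}$. Let $\cB_f$ be the $(-1)$-eigenspace of the hyperelliptic involution on the direct image of $\cB_{C_f}$ on $\PP^1$. The group $H^1(C_f,W_N\cO)$ is the quotient of $H^1_{\rm crys}(C_f)$ by $V^N$, and $F$ or $V$ is bijective on each of the \'etale and multiplicative parts. Hence
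\begin{equation}\label{EH1}
H^1(\PP^1,\cB_f)=M_f/(F^N,V^N)M_f.
\end{equation}

The differential of the de Rham--Witt complex \cite{Illusie} kills $F^NW_N\cO$. So at each geometric point there is an alternating pairing $\ang{a,b}=\Res(a\,db)$ on the sections of $\cB$ over the punctured formal disc, with values in $W_N(\bar k)$. Multiplication by an element of $F^NW_N\cO$ is self-adjoint, and $\ang{Va,b}=\sigma^{-1}\ang{a,Fb}$. The same formula defines pairings on $\cB_f$, since $a\,db$ descends to $\PP^1$.

The quotient $B=\cB/\mm\cB$ is $\cO/\cO^p$. We regard it as a vector bundle through $c\cdot b=c^pb$; then $B\cong\cO(-1)^{2m}$. Applying the Cartier operator to $a\,db$ gives Raynaud's symplectic form $B\times B\to\Omega^1$ \cite{Raynaud}.

We need coordinates. Let $R$ be \'etale over $k[z]$, or a localization or completion of such a ring. The subring $\tilde R\subset W_N(R)$ generated by $F^NW_N(R)$ and $[z]$ is a flat lift of $R$ to $W_N(k)$. Write $z$ for $[z]$ and $\varphi$ for $F|_{\tilde R}$, and put $\tilde B=\bigoplus_{a=1}^{p-1}z^a\varphi(\tilde R)$. Then
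\begin{equation}\label{Efree}
\cB(R)=\DD_N\otimes_W\tilde B,
\end{equation}
because both sides are filtered with quotients $F^iV^j(R/R^p)$ for $0\le i,j<N$. Let $\psi$ be the lifted Cartier operator on $\Omega^1_{\tilde R}$. It sends $\varphi(c)z^{p-1}dz$ to $c\,dz$, has kernel $\tilde B\,dz/z=d\tilde B$, and satisfies $\Res\psi\eta=\sigma^{-1}\Res\eta$. Thus $\ang{b,F^sb'}=0$ for $b,b'\in\tilde B$ and $s\ge1$. By adjointness of $F$ and $V$, it follows that $\ang{\cdot,\cdot}$ is the constant term of the skew-Hermitian $\DD_N$-valued form
\begin{equation}\label{Eherm}
\herm{\alpha b,\alpha'b'}=\alpha\,\Res(b\,db')\,\alpha'^*\qquad(\alpha,\alpha'\in\DD_N,\ b,b'\in\tilde B).
\end{equation}
Here the constant term of $c_0+\sum_{s\ge1}(c_sF^s+c_{-s}V^s)$ is $c_0$. An element of $\DD_N$ is zero if all its left multiples have constant term zero.

Let $\cL$ be the sheaf of endomorphisms of $\cB$ which commute with $\DD_N$ and with multiplication by $F^NW_N\cO$. Let $\cL^r$ consist of those with image in $\mm^r\cB$. For $0\le i,j<N$, let $\cL_{ij}$ be the sheaf of additive maps $u:B\to B$ such that $u(c^{p^i}\cdot b)=c^{p^j}\cdot u(b)$. This is the vector bundle $\mathcal{H}om({\rm Fr}^i_*B,{\rm Fr}^j_*B)$.

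\begin{lemma}\label{Lstructure}
\begin{enumerate}
\item[(a)] The graded ring of $\cL$ has $\cL^r/\cL^{r+1}=\bigoplus_{i+j=r}\cL_{ij}$.
\item[(b)] Every section $\tau$ of $\cL$ has an adjoint $\tau^*$ in $\cL$ for the residue pairings. On the graded ring, $*$ is the adjoint map $\cL_{ij}\to\cL_{ji}$ for the pairing on $B$.
\item[(c)] The sheaf $\cB_f$, with its two module structures and its pairings, is \'etale locally isomorphic to $\cB$, also at the branch points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{Efree}, a section of $\cL^r$ has a leading term $\sum_{i+j=r}F^iV^ju_{ij}$. Evaluate it on $F^{N-1-i}b$, commute with $F^N[c]$, and compare the components in $F^{N-1}V^jB$. This shows $u_{ij}\in\cL_{ij}$.

Conversely, $\tilde B$ is free over $\varphi^{i+1}\tilde R$. So any $u\in\cL_{ij}$ lifts to $\tilde u:\tilde B\to\tilde B$ with $\tilde u(\varphi^{i+1}(c)b)=\varphi^{j+1}(c)\tilde u(b)$. Extend $b\mapsto F^iV^j\tilde u(b)$ to a $\DD_N$-linear map. It commutes with $F^N(c)$ for $c\in\tilde R$. Indeed $F^N(c)F^sb=F^s(\varphi^{N-s}(c)b)$, and either $N-s\ge i+1$ or $F^{s+i}=0$; the check on $V^sb$ is similar. The subgroups $V^t\tilde R$ span $W_N(R)$, and $F^N(V^tc)b=V^t(F^N(c)F^tb)$. So the map lies in $\cL$.

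(b) The pairing $(b,b')\mapsto\psi^{i+1}(bb'\,dz/z)$ on $\tilde B$ is perfect over $\varphi^{i+1}\tilde R$. Hence $\tilde u$ has a transpose $\tilde u^t$ of type $(j,i)$, defined by
\[
\psi^{j+1}(\tilde u(b)b'\,dz/z)=\psi^{i+1}(b\,\tilde u^t(b')\,dz/z).
\]
Let $\vartheta$ be the $\DD_N$-linear extension of $z\,d/dz:\tilde B\to\tilde B$. It lies in $\cL$, because the derivative of $\varphi^t(c)$ is divisible by $p^t$, and it is invertible modulo $\mm$. By \eqref{Eherm}, the adjoint of $F^iV^j\tilde u$ is $\vartheta^{-1}(F^jV^i\tilde u^t)\vartheta$. These maps span $\cL$.

(c) Only branch points need an argument. There $C_f$ has coordinate $\sqrt z$, where $z$ is a coordinate on $\PP^1$. Formula \eqref{Efree} on $C_f$ gives $\cB_f=\DD_N\otimes\tilde B_f$. The module $\tilde B_f$ has $\varphi(\tilde R)$-basis $z^a$, with $a\in\frac12+\mathbb Z$, $0<a<p$ and $a\ne p/2$. It has rank $2m$, and $z^a$ pairs perfectly with $z^{p-a}$. Choose a $\varphi(\tilde R)$-linear isomorphism $\tilde B\to\tilde B_f$ which is symplectic modulo $p$. As in (a) and (b), it extends to a module isomorphism $\iota:\cB\to\cB_f$ having an adjoint. Then $\iota^*\iota\in1+\cL^1$, and $\iota(\iota^*\iota)^{-1/2}$ respects the pairings.
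\end{proof}

\subsection{Forms and their masses}

Let $\cG=\{\tau\in\cL:\tau^*\tau=1\}$ and $\cG^r=\cG\cap(1+\cL^r)$. Since $2$ is invertible and $\cL^1$ is nilpotent, the correction $\tau\mapsto\tau(\tau^*\tau)^{-1/2}$ gives
\[
\cG/\cG^1=\Sp(B),\qquad \cG^r/\cG^{r+1}=Z^r:=\Big\{u\in\bigoplus_{i+j=r}\cL_{ij}:u^*=-u\Big\}\quad(r\ge1),
\]
also on sections over affine schemes. Each $Z^r$ is a vector bundle, self-dual under $\tr(uu')$, and $\cG^{2N}=1$. It follows that $\cG$ satisfies weak approximation, and that its torsors over $K$ and over complete local rings of $\PP^1$ are trivial.

A \emph{form} is a twist $\cE$ of $\cB$ by a $\cG$-torsor on $\PP^1$. By Lemma \ref{Lstructure}, each $\cB_f$ is a form. The symplectic bundle $\cE/\mm\cE$ is isomorphic to
\[
E_{\mathbf b}=\bigoplus_{i=1}^m\cO(b_i-1)\oplus\cO(-b_i-1)
\]
for unique $b_1\ge\dots\ge b_m\ge0$. Put $h(\cE)=b_1$.

Let $\Aa$ be the ring of adeles of $K$. The space $X=\cG(K)\backslash\cG(\Aa)$ has compact fibers over $\Sp_{2m}(K)\backslash\Sp_{2m}(\Aa)$ and carries an invariant probability measure $\vol$. For $c\in K^{\rm sep}$ write $\{c\}=[c]^{p^{3N}}$. Then $\cB_f(K)=\{\sqrt f\}\cB(K)$ inside $\cB(K^{\rm sep})$, so the automorphism group of $\cB_f(K)$ is $\cG(K)$ for every $f$. For $\omega\in\cG(\Aa)$, let $\omega\cB_f$ be the form obtained by moving the completed stalk at each place $v$ by $\omega_v$. Let $\cK(f)\subset\cG(\Aa)$ be the stabilizer of $\cB_f$. Then $X/\cK(f)$ is the set of isomorphism classes of forms. So, for every $f$, the map $\omega\mapsto\omega\cB_f$ carries $\vol$ to the same probability measure
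\[
\mu(\cE)=\text{const}/|\Aut\cE|.
\]
The image of $\mu$ on symplectic bundles is proportional to $1/|\Aut E_{\mathbf b}|$. We have $|\Aut E_{\mathbf b}|\ge q^{2b_1}$, and the filtration of $\cG$ gives $|\Aut\cE|\le q^{O(h(\cE)+1)}$. Therefore
\begin{equation}\label{Etail}
\mu\{h\ge t\}=O(q^{-t}),\qquad \#\{\cE:h(\cE)\le t\}\le q^{O(t+1)}.
\end{equation}

The factor of $\cK(f)$ at a prime $\pi$ is $\cK_\pi=\cG(O_\pi)$ if $\pi\nmid f$. If $\pi\mid f$, it is a group $\cK_\pi'$ independent of $f$. The factor at $\infty$ depends only on the parity of $\deg f$.

\begin{lemma}\label{Llevel}
If $\tau\in\cL(O_\pi)$ has image in $[\pi]^{p^N}\cB(O_\pi)$, then $\tau$ preserves $\cB_\pi(O_\pi)$. For $r\ge1$, the image of $\cK_\pi\cap\cK_\pi'\cap\cG^r$ in $Z^r$ contains $\pi^{p^{2N}}Z^r(O_\pi)$.
\end{lemma}

\begin{proof}
With $\varepsilon=[\sqrt\pi]^{p^N}$ we have $\varepsilon\cB(O_\pi)\subset\cB_\pi(O_\pi)\subset\varepsilon^{-1}\cB(O_\pi)$, which gives the first claim. The construction in Lemma \ref{Lstructure}(a) lifts each element of $\pi^{p^{2N}}Z^r(O_\pi)$ to such a $\tau$. Then $\tau'=(\tau-\tau^*)/4$ preserves both stalks, and $(1+\tau')(1-\tau')^{-1}$ is the required element.
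\end{proof}

\subsection{Isomorphisms as matrices}\label{Smatrices}

Put $L_f=\{\sqrt f\}\cB_f$, a sheaf of lattices in $\cB(K)$. At a prime $\pi\nmid f$ it equals $\cB$. At a prime $\pi\mid f$ it depends only on $\pi$, and lies between $\{\pi\}\cB$ and $\cB$. If $u$ is monic of even degree $d$, then $L_{fu}=\{x\}^{d/2}L_f$ at $\infty$.

Let $\tilde\cG$ be the group of automorphisms of $\cB(K)$ of the shape $\gamma=\{\sqrt c\}\tau$, with $c\in K^\times$ and $\tau\in\cG(K^{\rm sep})$. Call $c$ the \emph{multiplier}; the elements with multiplier $1$ form $\cG(K)$. An isomorphism of forms $\cB_{f'}\to\cB_f$ is the same as an element $\gamma\in\tilde\cG$ with multiplier $f/f'$ and $\gamma L_{f'}=L_f$. We then write $\gamma:f'\to f$.

Modulo $\mm$ we rescale. Put $B_K=K/K^p$ and $\bar\gamma=\sqrt c\cdot(\tau\bmod\mm)\in\GSp(B_K)$. Put $\sL_f=\sqrt f\cdot(\cB_f/\mm\cB_f)$, so that $\bar\gamma\sL_{f'}=\sL_f$. Over the affine line, $\sL_f$ is the image of $f^{m+1}\cO$ in $\cO/\cO^p$, that is,
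\begin{equation}\label{Elattice}
\sL_f=\{v\in B: f^m\text{ divides }dv/dx\}.
\end{equation}

Now use the coordinate $x$, and let $\tilde R$ act on $\cB(R)$ through $F^{2N}$. By \eqref{Efree}, a fixed finite set of monomials identifies $\cB(R)$ with a module $\bigoplus_i\tilde R/p^{a_i}$. The automorphisms of $\bigoplus_iW_{a_i}$ form a linear algebraic group $\mathbf J$ over $k$, whose coordinates are the Witt components of the matrix entries. Since $\tilde R\subset W_N(R)$, we obtain a homomorphism
\[
\theta:\tilde\cG\to\mathbf J(K),
\]
and compatible continuous homomorphisms $\cG(K_\pi)\to\mathbf J(K_\pi)$. Fix a closed embedding of $\mathbf J$ in a general linear group. The degree of a closed subset is the sum of the degrees of its components.

Let $\bG$ and $\bG_0$ be the Zariski closures of $\theta(\tilde\cG)$ and $\theta(\cG(K))$, and put $D=\dim\bG$. The elements $\theta\{c\}$ lie in the one-dimensional torus of Teichm\"uller scalars. This torus meets $\bG_0$ in a finite group, because the determinant modulo $p$ is trivial on $\bG_0$. Every square in $\tilde\cG$ lies in $\{K^\times\}\cG(K)$. Hence $D=\dim\bG_0+1$.

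\begin{lemma}\label{Lreduce}
The reduction of $\theta$ modulo $\pi$ maps $\cK_\pi$ onto a group of order $O(|\pi|^{D-1})$, with kernel contained in $\cK_\pi'$.
\end{lemma}

\begin{proof}
By weak approximation, the image lies in the reduction of a fixed model of $\bG_0$. If the Witt components of $c$ are divisible by $\pi$, then $F^N(c)\in[\pi]W_N(O_\pi)$. So Lemma \ref{Llevel} applies to $\kappa^{\pm1}-1$ for $\kappa$ in the kernel.
\end{proof}

Call a $K$-point of a fixed quasi-projective $k$-variety \emph{small} if its coordinates are rational functions of degree $O(n)$. Suppose $\gamma:f'\to f$, with $\deg f,\deg f'\le n$. Then $\{f'\}\gamma$ and $\{f\}\gamma^{-1}$ are regular on the affine line, with poles of order $O(n)$ at $\infty$. So $\theta(\gamma)$ and $\bar\gamma$ are small, and are integral at primes not dividing $ff'$. Linear algebra on boundedly many small objects produces small objects. We also use the following, which holds because a nonzero small function has $O(n)$ zeros and poles.
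\begin{quote}
(S) Given a fixed finite stratification of the variety, a small point specializes within its own stratum at all but $O(n)$ primes.
\end{quote}

\subsection{The osculating Lagrangian}

The space $B_K\otimes_{K^p}K$ has basis $z,\dots,z^{p-1}$, where $z=x\otimes1-1\otimes x$. The operator $\partial=1\otimes d/dx$ satisfies $\partial z^a=-az^{a-1}$ and commutes with $\End_{K^p}B_K$. Let $\ell$ be the span of $z^{m+1},\dots,z^{p-1}$. By \eqref{Elattice}, its specialization $\ell_\pi$ at a prime $\pi\mid f$ is the image of $\sL_f$ in the fiber of $B$.

\begin{lemma}\label{Losc}
Every $m$-dimensional subspace of $B_K$ is transverse to $\ell$. An endomorphism of $B_K$ which preserves $\ell$ is a scalar.
\end{lemma}

\begin{proof}
The first claim says that $m$ functions $dv_i/dx$ which are independent over $K^p$ have nonzero Wronskian. For the second, let $\ell_a$ be the span of $z^a,\dots,z^{p-1}$. Then $\ell_{a-1}$ is spanned by $\ell_a$ and $\partial\ell_a$, while $\ell_{a+1}=\{v\in\ell_a:\partial v\in\ell_a\}$. So the endomorphism preserves the whole flag. As $\partial$ identifies the successive quotients, it has a single eigenvalue, which lies in $K^p$ because the trace does. After subtracting this eigenvalue, it kills $z^{p-1}$ and hence all derivatives of $z^{p-1}$.
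\end{proof}

\section{Modifications of forms}\label{Smod}

\subsection{A first bound on instability}

The next result shows that, up to a small error, most $k$-rational modifications are as balanced as the geometrically generic one. The device of adding $p$-th powers is borrowed from \cite{Poonen}. All twists are taken at $\infty$. For a subsheaf $\sL\subset B(n)$ and a polynomial $u$, let $\sL^u$ be the subsheaf on which $u^m$ divides $dv/dx$ over the affine line.

\begin{proposition}\label{Ptight}
Let $d,e$ be integers with $e\ge\log^2n$ and $\sqrt{ne}\log^2n\le d\le n$. Let $\sL\subset B(n)\otimes\bar k$ have rank $2m$ and slope $\lambda\ge-n$, and suppose the degrees of its summands differ by at most $d/3$. For all but a proportion $q^{-e}$ of the monic $u\in k[x]$ of degree $d$, every summand of $\sL^u$ has degree at most
\[
\lambda-d/2+O(\sqrt{ne}\log n).
\]
\end{proposition}

\begin{proof}
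For $0\ne u\in\bar k[x]$ of degree at most $n$ and $|j|=O(n)$, write $\cP_j(u)$ for the condition $H^0(\sL^u(j))\ne0$. It says that the linear equation $dv/dx=u^mw$ has a nonzero solution, with $v\in H^0(\sL(j))$ and $w\in\bar k[x]$. So it is invariant under scaling $u$, and is defined by the vanishing of minors of degree $O(n)$.

\step{Generic modifications.} Let $d'=d-2pe$. By Lemma \ref{Losc}, modification at a general point lowers the $m$ largest of the $2m$ degrees by one. Over two consecutive steps, the maximum drops at least once and the minimum drops at most once. For the maximum to stay, or the minimum to drop, more than $m$ degrees must take that extreme value. Both can happen within two steps only if the maximum and minimum differed by at most $1$. So for general $u$ of degree $d'$, all degrees of $\sL^u$ are within $2$ of $\lambda-d'/2$. Thus $\cP_{j_0}(u)$ fails for $j_0=\lfloor d'/2-\lambda\rfloor-3$. Given the degree of the minors, it fails for some $u^*$ defined over an extension of $k$ of degree $J=O(\log n)$. Write $u^*=\sum_{i=1}^J\alpha_iu_i$, with $\alpha_i\in\bar k$ and $u_i\in k[x]$ of degree at most $d'$.

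\step{Claim:} Let $r=\lceil\sqrt{n/e}\,\rceil$, and let $u\in\bar k[x]$ be monic of degree $d$. Suppose $\cP_j(u+s^pu_i)$ holds for $r$ distinct polynomials $s$ of degree less than $2e$. Then $\cP_{j+\Delta}(u+Tu_i)$ holds for all $T\in\bar k$, where $\Delta=O(\sqrt{ne})$.

Let $(v_l,w_l)$ be a solution for $s_l$. By counting dimensions, there are $c_l\in\bar k[x^p]$ of degree $O(n/r)$, not all zero, with $\sum_lc_ls_l^{pt}w_l=0$ for $0\le t<m$. Put
\[
(v(T),w(T))=\sum_l\frac{c_l\,(v_l,w_l)}{T-s_l^p}.
\]
Then
\[
(u+Tu_i)^mw(T)-\frac{dv(T)}{dx}=\sum_lc_lw_l\,\frac{(u+Tu_i)^m-(u+s_l^pu_i)^m}{T-s_l^p}=0,
\]
because the fraction is a polynomial of degree less than $m$ in $s_l^p$. Multiplying by $\prod_l(T-s_l^p)$ gives a nonzero solution, polynomial in $T$, in twist $j+O(n/r+re)$. As the condition is closed, this proves the claim.

\step{Conclusion.} Suppose $\cP_{j_0-J\Delta}$ holds for a proportion at least $q^{-e}$ of monic $u$. For some $u_0$, it then holds at $u_0+\sum s_i^pu_i$ for that proportion of the tuples $(s_i)$ in $k[x]$ of degree less than $2e$. Use the claim to replace each $s_i^p$ in turn by a prescribed constant. Each step lowers the proportion by at most $rq^{-2e}$, and $Jrq^{-2e}<q^{-e}$. So $\cP_{j_0}(u_0+Tu^*)$ holds for all $T\in\bar k$. Letting $T\to\infty$ gives $\cP_{j_0}(u^*)$, a contradiction.
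\end{proof}

Put $H=\lfloor n^{0.6}\rfloor$, and call a squarefree $f$ \emph{balanced} if $h(\cB_f)\le H$.

\begin{corollary}\label{Cbalanced}
Among the polynomials of a given degree $d\in[n/2,n]$, those which are squarefree and not balanced have proportion at most $q^{-\log^2n}$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{Ptight} to $B$, noting that $\sL_f\subset B^f(\lceil d/2\rceil)$.
\end{proof}

\subsection{Random modifications}

\begin{proposition}\label{Phecke}
There is a constant $c>0$ with the following property. Let $\pi$ be a prime of even degree $d$, let $\Lambda$ be a product of primes of even degree, and suppose $f\pi\Lambda$ is squarefree. Let $\Theta:X\to[-1,1]$ be right invariant under $\cK=\cK(f\pi)\cap\cK(f\pi\Lambda)$. If $\omega\in\cG(\Aa)$ satisfies $h(\omega\cB_f)+\deg\Lambda+1\le cd$, then
\[
\Big|\int_{\cK_\pi}\Theta(\omega\kappa)\,d\kappa-\int_X\Theta\Big|\le q^{-cd}.
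\]
\end{proposition}

\begin{proof}
Put $h_0=h(\omega\cB_f)+\deg\Lambda+1$. Let $\Theta_r(\omega)$ be the average of $\Theta(u\omega)$ over the compact space $\cG^r(K)\backslash\cG^r(\Aa)$. Then $\Theta_{2N}=\Theta$. We treat $\Theta_1$ and each difference $\Theta_{r+1}-\Theta_r$ separately.

\step{The symplectic quotient.} The function $\Theta_1$ lives on $\Sp_{2m}(K)\backslash\Sp_{2m}(\Aa)$. By strong approximation, the space $L^2_0$ of functions of mean zero has no nonzero $\Sp_{2m}(K_\pi)$-invariant vector. Since $m\ge2$, Oh's bound \cite[Thm.\ 1.1]{Oh} applies. It shows that matrix coefficients of $\Sp_{2m}(O_\pi)$-fixed unit vectors of $L^2_0$ are $O(|\pi|^{-1/2})$ outside $\Sp_{2m}(O_\pi)$, uniformly in $\pi$.

Let $P$ and $P'$ be the projections of $L^2_0$ to the vectors fixed by $\cK_\pi$ and by $\cK'_\pi$. The lattice $B(O_\pi)$ corresponds to a Lagrangian in the fiber of $\sL_\pi$, and $\cK_\pi'$ permutes those Lagrangians transitively. So a proportion at most $1/|\pi|$ of $\cK_\pi'$ maps into $\Sp_{2m}(O_\pi)$. Therefore $\|PP'\|^2=\|PP'P\|=O(|\pi|^{-1/2})$. The function $P(\Theta_1-\int\Theta)$ thus has norm $O(q^{-d/4})$. By Lemma \ref{Lreduce} and the bound on automorphism groups, it is constant on a neighborhood of $\omega$ of volume at least $q^{-O(h_0)}$. So its value at $\omega$ is at most $q^{O(h_0)-d/4}$ in absolute value.

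\step{The unipotent layers.} Fix $r\ge1$ and $\kappa\in\cK_\pi$. Expand $u\mapsto\Theta_{r+1}(u\omega\kappa)$ in characters of $Z^r(\Aa)/Z^r(K)$. These are indexed by $\zeta\in Z^r(K)$, through $\sum\Res\tr(\zeta u)\,dx$, and the constant term is $\Theta_r(\omega\kappa)$. Now average over $\cG^r(O_\pi)\kappa$. Let $E$ be the bundle $\omega\cB_f/\mm\omega\cB_f$, and let $Z^r_E$ be the corresponding twist of $Z^r$. By self-duality and Lemma \ref{Llevel}, a character $\zeta$ survives only if
\begin{enumerate}
\item[(1)] $\zeta$ is a global section of $Z^r_E$ with poles of order $O(1)$ along $\Lambda$; and
\item[(2)] each component $\zeta_{ij}$ preserves the stalk at $\pi$ of $\omega\kappa\cB_{f\pi}$ modulo $\mm$.
\end{enumerate}
There are at most $q^{O(h_0)}$ sections as in (1). We show that each nonzero one satisfies (2) for a proportion at most $2/|\pi|$ of $\kappa$. The average of $\Theta_{r+1}-\Theta_r$ over $\omega\cK_\pi$ is then at most $q^{O(h_0)-d}$ in absolute value, which completes the proof.

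Choose a symplectic basis of $E$ over $k[x]$ adapted to its splitting. Since $\zeta$ is skew, some $\zeta_{ij}$ with $s=j-i\ge0$ is nonzero. In terms of Hasse derivatives and the coordinatewise Frobenius,
\[
\zeta_{ij}(b)=\sum_{a\le l}A_a\,(\partial^{[a]}b)^{(p^s)},\qquad l<p^i,\quad A_l\ne0.
\]
The entries of the matrices $A_a$ have degree $O(h_0)$. For $c$ small, they are therefore integral at $\pi$, and $A_l\not\equiv0\bmod\pi$. Let $t=x-\alpha$, where $\alpha$ is a root of $\pi$. After an unramified extension, the stalk in (2) is spanned by $t^{-1/2}\ell'$ and $t^{1/2}E$. Here $\ell'$ is a uniformly random Lagrangian over the residue field.

Write $l=\sum l_\nu p^\nu$ in base $p$, and put $\beta=-\frac12+\sum\max(0,l_\nu-m)p^\nu$. All $p$-adic digits of $-\frac12$ equal $m$, so $\binom\beta l\not\equiv0\bmod p$. Also $\beta-l=-\frac12-\sum\min(l_\nu,m)p^\nu$. For $v\in\ell'$, the vector $t^\beta v$ lies in the stalk, and
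\[
\zeta_{ij}(t^\beta v)=\binom\beta lA_l(\alpha)v^{(p^s)}\,t^{p^s(\beta-l)}+\text{higher terms}.
\]
Unless $l=s=0$, this exponent is less than $-\frac12$. Then (2) forces $A_l(\alpha)v^{(p^s)}=0$ on $\ell'$. If $l=s=0$, then $A_0(\alpha)$ is a nonzero element of $\spl_{2m}$, and (2) forces the associated quadratic form to vanish on $\ell'$. A random nonzero vector of $\ell'$ is uniformly distributed, so either event has probability at most $2/|\pi|$.
\end{proof}

\section{Zariski density}\label{Sdense}

\subsection{The group generated by isomorphisms}

The following proposition plays the role of a monodromy theorem.

\begin{proposition}\label{Pdense}
Fix $\epsilon>0$. Let $d\ge n^{0.7}$ be even, let $\log^2n\le e\le d^2n^{-1-\epsilon}$, and let $f$ be balanced of degree at most $n-d$. Let $S$ be a set of at least $q^{d-e}$ primes $\rho$ of degree $d$ with $f\rho$ balanced. Suppose given $\rho_0\in S$ and isomorphisms $\gamma_\rho:f\rho_0\to f\rho$ for all $\rho\in S$, and let $\Gamma$ be the group they generate. Then the Zariski closure of $\theta(\Gamma)$ has dimension $D$.
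\end{proposition}

We use strong approximation in the following form \cite[Thm.\ 3.6]{Pink98}, \cite[Thm.\ 0.2]{Pink00}. Let $p\ge5$, and let $\bar\Gamma\subset\GSp_{2m}(K)$ be finitely generated with Zariski dense image in $\PGSp_{2m}$. Then that image lies in the $K_0$-points of a form of $\PGSp_{2m}$ over a global subfield $K_0\subset K$, with the following property. Outside finitely many places, the closure of $[\bar\Gamma,\bar\Gamma]$ in the adelic points of the simply connected cover is open.

\begin{proof}
Let $\bar\Gamma\subset\GSp(B_K)$ be the image of $\Gamma$. For $\rho\ne\rho_0$, the element $\gamma_\rho$ carries $\cB(O_\rho)$ to the stalk of $L_\rho$.

\step{Step 1: $B_K$ is absolutely irreducible.} The algebra spanned by $\bar\Gamma$ has a small basis, and so does its commutant. A small element of the commutant is integral at all but $O(n)$ primes $\rho\in S$, and at these it preserves $\ell_\rho$. By (S) it preserves $\ell$, so it is scalar by Lemma \ref{Losc}. It remains to show that the algebra is semisimple. Since $2m<p$, its radical is the kernel of the trace form. If the radical is nonzero, it gives a small invariant subspace $U\ne0,B_K$. Replacing $U$ by $U^\perp$ if necessary, assume $\dim U\ge m$.

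Let $Q$ be the image of $\sL_f$ in $B_K/U$. By Lemma \ref{Losc} and (S), the image of $\sL_{f\rho}=\sL_f^\rho(d/2)$ is $Q(d/2)$ for all but $O(n)$ primes $\rho$. For these primes, the maps induced by the $\bar\gamma_\rho$ differ by automorphisms of $Q$. Such automorphisms act on the last Harder--Narasimhan quotient $\cO(b)^j$ of $Q$ through $\GL_j(k)$. So there are a surjection $w:\sL_f\to\cO(b)$ and a subset $S'\subset S$, of proportion bounded below, such that the surjection
\[
w\bar\gamma_\rho:\sL_{f\rho_0}\to\cO(b+d/2)
\]
is the same for all $\rho\in S'$. Here $b\ge-H-1$, because $f$ is balanced.

The bundle $\sL_{f\rho_0}(H+1)$ is globally generated. Choose a section $v$ whose image does not vanish at $\infty$. That image is a polynomial of degree at least $d/2$; let $c_0\in\bar k[x]$ be a factor of degree $\lfloor d/8\rfloor$. Let $\sL\subset\sL_f\otimes\bar k$ be the subsheaf on which $c_0$ divides $w$. Its slope is $-1-\lfloor d/8\rfloor/2m$, and its degrees differ by at most $2H+d/8$. For each $\rho\in S'$, the section $\bar\gamma_\rho v$ shows that $\sL^\rho$ has a summand of degree at least $-d/2-H-1$. This contradicts Proposition \ref{Ptight}, applied with $\lceil2e\rceil$.

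\step{Step 2: $\spl(B_K)$ is absolutely irreducible.} Let $\cA\subset\End(\spl)$ be the algebra spanned by $\Ad\bar\Gamma$, and let $\hh=\{Y\in\mathfrak{gsp}:\ad Y\in\cA\}$. Both are small, and $\hh$ is a Lie algebra normalized by $\bar\Gamma$. As $\spl$ is absolutely simple, it suffices to show that $\hh\supset\spl$.

Let $R$ be the reduced group $\{\tau\in\GSp:\Ad\tau\in\cA\}$ over $\bar K$. By Step 1, $R^0$ is reductive. Stratify the variety of subalgebras of $\End(\spl)$, by spreading out and noetherian induction. We arrange that, over a finite cover of each stratum, these reduced groups form a smooth subgroup scheme of $\GSp$ whose components all have sections. We also arrange that its identity component is either split reductive or has no reductive fiber. By (S), for all but $O(n)$ primes $\rho$ the group $R$ has such a reductive model over a discrete valuation ring $O'$ finite over $O_\rho$.

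The Cartan decomposition gives $\bar\gamma_\rho=k_1\chi(\varpi)k_2$. Here $k_i\in R(O')$, the element $\varpi$ is a uniformizer, and $\chi$ is a cocharacter of a split torus of $R$. The elementary divisors of $\bar\gamma_\rho$ are $1$ and $\rho$. So $\chi$ is a multiple of a cocharacter with weights $0$ and $1$ on $B$. Conjugate the derivative of the latter by $k_1$. We find that the reduction of $\hh$ contains, over $\bar k$, an element acting as $0$ on $\ell_\rho$ and as $1$ on the quotient. This is a linear condition. By (S), the algebra $\hh\otimes_{K^p}K$ contains an idempotent $J$ with kernel $\ell$.

It also contains $[\partial,J]$, and the components of $[\partial,J]$ in the eigenspaces of $\ad J$. One of these is $J[\partial,J](1-J)$. It has rank one, because $\partial:\ell\to(B_K\otimes K)/\ell$ has rank one. Now work over $\bar K$, and identify $\spl$ with the symmetric square of $B_{\bar K}$. The closed cone $\Sigma=\{v:v^2\in\hh\}$ is nonzero, so it spans $B_{\bar K}$ by Step 1. If $v,v'\in\Sigma$ are not orthogonal, then $vv'$ is a multiple of $[v^2,v'^2]$, so their span lies in $\Sigma$.

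Let $U$ be a maximal linear subspace of $\Sigma$. By the last remark and closedness, $\Sigma\subset U\cup U^\perp$. Hence $B_{\bar K}=U\oplus U^\perp$ and $\hh\supset\spl(U)$. As an $\spl(U)$-module, $\hh$ is the sum of a block diagonal part and $U\otimes U'$, for some $U'\subset U^\perp$. If $0\ne v\in U'$, then brackets of elements of $U\otimes v$ give $v^2\in\hh$. Then $U+\bar Kv\subset\Sigma$, against maximality. So $\hh$ commutes with the projection to $U$. But the commutant of $\hh$ is defined over $K^p$ and preserves $\ker J=\ell$. It is therefore scalar, and $U=B_{\bar K}$.

\step{Step 3: the symplectic quotient.} By Step 2, boundedly many small elements of $\Ad\bar\Gamma$ form a basis of $\End(\spl)$. They form an integral basis at some $\rho\in S\setminus\{\rho_0\}$. There $\Ad\bar\gamma_\rho$ has a pole of order exactly one. So the trace of some element of $\Ad\bar\Gamma$ has a simple pole. In particular $\Ad\bar\Gamma$ is infinite. The Lie algebra of its Zariski closure is a nonzero invariant subspace of $\spl$, so $\bar\Gamma$ has dense image in $\PGSp_{2m}$.

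The field $K_0$ contains the trace just found, so $K/K_0$ is separable. Thus infinitely many primes $v$ of $K$ have the same completion in $K_0$. Let $\Delta_v$ be the closure of $[\Gamma,\Gamma]\subset\cG(K)$ in $\cG(K_v)$. We conclude that, for infinitely many $v$, the group $\Gamma$ is integral at $v$ and $\Delta_v\subset\cK_v$ maps onto $\Sp_{2m}(O_v)$. From now on $v$ is such a prime, of large degree. Let $\Delta_v^r$ be the image of $\Delta_v\cap\cG^r$ in $Z^r(O_v)$. It is a closed subgroup stable under $\Sp_{2m}(O_v)$.

\step{Step 4: the first unipotent layer.} We show that $\Delta_v^1=Z^1(O_v)$ for some $v$. In a symplectic basis, an element of $Z^1=\cL_{10}$ is a matrix $A$ followed by the coordinatewise Cartier operator. So $Z^1(O_v)=M_{2m}(O_v)$, with $\tau$ acting by $A\mapsto\tau^{(p)}A\tau^{-1}$.

Let $T$ be the group of Teichm\"uller points of the diagonal torus. Its weights on $Z^1$ are $\pm e_i\pm pe_j$. As $p\ge5$, these vectors are distinct from each other and from the roots, and none of them and no root is divisible by $p$. For $\deg v$ large, the corresponding $\ff_p[T]$-modules are therefore irreducible, nontrivial and pairwise nonisomorphic. So $\Delta_v^1$ is the sum of its intersections with the weight lines. Applying root elements shows that $\Delta_v^1=M_{2m}(I)$ for an ideal $I\subset O_v$.

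Let $\bar Z=M_{2m}(O_v/v)$. Then $H^0$ and continuous $H^1$ of $\Sp_{2m}(O_v)$ in $\bar Z$ vanish. For $H^1$, restrict to an Iwahori subgroup $T\ltimes I^+$, which has index prime to $p$, and filter $\bar Z$ by weights. There is no nonzero $T$-equivariant homomorphism from $I^+$ to a weight line, because $I^+$ is generated by subgroups on which $T$ acts trivially or by a root.

The group $\Gamma$ acts $K^{p^2}$-linearly on $\cB(K)/(F^2,V)=K/K^{p^2}$. It therefore acts affinely on the set of $K^{p^2}$-linear retractions $K/K^{p^2}\to K^p/K^{p^2}$. This set is a torsor under $M_{2m}(K)=Z^1(K)$, and $\cG^1$ acts by the corresponding translations. Suppose $I\ne O_v$ for all our primes $v$. Then the action of $\Delta_v$ on the torsor modulo $v$ factors through $\Sp_{2m}(O_v)$. It has a unique fixed point, which must be fixed by $\Gamma$. A linear system soluble modulo infinitely many primes is soluble over $K$. So some retraction $\tau$ commutes with $\Gamma$, and we may take it small.

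For all but $O(n)$ primes $\rho\in S$, the map $\tau$ preserves the image of $O_\rho$. It then also preserves the image of $L_\rho$, which up to a scalar is that of $\rho^bO_\rho$ with $b=(p^2+1)/2=mp+m+1$. Apply (S) in $(K/K^{p^2})\otimes_{K^{p^2}}K$, which has basis $z,\dots,z^{p^2-1}$. We get that $\tau(z^b)$ lies in the span of the $z^{pj}$ with $j>m$. This span is stable under $\partial$, and $\partial^{m+1}z^b=\pm(m+1)!\,z^{mp}$. So it contains $\tau(z^{mp})=z^{mp}$, which is false.

\step{Step 5: the remaining layers.} Fix $v$ as in Step 4. Let $\cD_{ij}$ be the group of additive maps $u:O_v\to O_v$ with $u(c^{p^i}b)=c^{p^j}u(b)$. Put $\cD_r=\bigoplus\cD_{ij}$, over $i+j=r$ with $i,j<N$. The group $\cD_{ij}$ is spanned by the operators $c\circ{\rm Fr}^j\circ{\rm Car}^i\circ c'$, where Car is the Cartier operator. So $\cD_1\cD_r=\cD_{r+1}$. Moreover $Z^r(O_v)$ consists of the block matrices
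\[
\begin{pmatrix}A&A'\\A''&-A^*\end{pmatrix}
\]
over $\cD_r$ with $A'$ and $A''$ Hermitian. Thus each short root space is a copy of $\cD_r$, and each long root space is a copy of its self-adjoint part.

Assume $\Delta_v^r=Z^r(O_v)$. Then $\Delta_v^{r+1}$ contains $[Z^1,Z^r]$. Taking $A=uE_{11}$ and $A=u'E_{12}$, and using the Weyl group, shows that it contains all short root spaces. It is also stable under brackets with root elements $Y\in\spl(O_v)$: these have square zero, and we can subtract the conjugates by $1+Y$ and $1-Y$. Such brackets give the long root spaces, and then the elements $A=uE_{ii}$ with $u=u^*$. From
\[
[uE_{12},cE_{21}]-[ucE_{12},E_{21}]=(uc-cu)E_{22}
\]
we also get $A=uE_{ii}$ for $u\in[O_v,\cD_{r+1}]$.

These two kinds of $u$ span $\cD_{r+1}$. For $i\ne j$, commutators with a generator of the residue field give all of $\cD_{ij}$. The group $\cD_{ii}$ consists of the differential operators of order less than $p^i$. Commutators with $x$ give those of order less than $p^i-1$. Since $p^i-1$ is even, every top symbol is that of a self-adjoint operator. Hence $\Delta_v^{r+1}=Z^{r+1}(O_v)$, and by induction $\Delta_v=\cK_v$.

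The Zariski closure of $\theta(\Gamma)$ therefore contains $\theta(\cG(K)\cap\cK_v)$. By weak approximation, $\cG(K)\cap\cK_v$ is dense in $\cG(K_{v'})$ for another prime $v'$. So the closure contains $\bG_0$. It also contains $\theta\{\rho/\rho_0\}$, because $\gamma_\rho^2\in\{\rho/\rho_0\}\cG(K)$. This scalar has infinite order, so the dimension is $D$.
\end{proof}

\subsection{Escaping subvarieties}

For $1\le i\le D+1$, put $\epsilon_i=5^{i-D-1}/10$, and let $d_i$ be an even integer with
\begin{equation}\label{Escales}
n^{1-2\epsilon_i}\le d_i\le n^{1-\epsilon_i}.
\end{equation}
Then $d_{D+1}\ge n^{0.8}$ and $d_{i+1}\le d_i^2n^{-1-\epsilon_i}$. Let $f_0$ be a polynomial of degree at most $n-\sum d_i$. Consider products $f_0\rho_1\cdots\rho_i$, where $\rho_j$ is a prime of degree $d_j$. Call such a product \emph{good} if $f_0\rho_1\cdots\rho_j$ is squarefree and balanced for all $0\le j\le i$.

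The next argument is a variant of escape from subvarieties \cite{EMO}. The separation of the scales $d_i$ pays for the pigeonhole principle at each step.

\begin{proposition}\label{Pescape}
Fix $C\ge1$ and $0\le i\le D$. Let $\cA$ be a set of at least $q^{d_1+\dots+d_i-Cd_{i+1}}$ good products $f_0\rho_1\cdots\rho_i$. Suppose given $f^*\in\cA$ and isomorphisms $\gamma_f:f^*\to f$ for all $f\in\cA$. Then no closed subset $Y\subset\bG_{\bar K}$ of dimension less than $i$ and degree at most $q^{Cd_{i+1}}$ contains all the $\theta(\gamma_f)$.
\end{proposition}

\begin{proof}
We omit $\theta$ and use induction on $i$. For $i=0$, the set $Y$ is empty and $\cA$ is not. Suppose $i\ge1$ and $Y$ exists. Replace $Y$ by an irreducible component containing a proportion at least $q^{-Cd_{i+1}}$ of the $\gamma_f$. Put $e=3Cd_{i+1}$. Then there are at least $q^{d_1+\dots+d_{i-1}-e}$ products $f=f_0\rho_1\cdots\rho_{i-1}$ such that $f\rho\in\cA$ and $\gamma_{f\rho}\in Y$ for at least $q^{d_i-e}$ primes $\rho$.

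For each such $f$, choose one of these primes, $\rho_0$. By Proposition \ref{Pdense}, the elements $\nu=\gamma_{f\rho_0}^{-1}\gamma_{f\rho}$ generate a group whose closure has dimension $D$. The stabilizer of $Y$ under right translation has dimension at most $\dim Y<D$. So there is a $\rho$ for which $Y\nu^{-1}\ne Y$. Then $\gamma_{f\rho_0}$ lies in $Y\cap Y\nu^{-1}$. This set has dimension less than $i-1$ and, by B\'ezout's theorem, degree at most $q^{2Cd_{i+1}}$.

As $f$ varies, there are at most $q^{O(d_i)}$ possible triples $(\rho_0,\rho,\nu)$. Indeed, $\nu L_{f^*}$ differs from $L_{f^*}$ only at $\rho_0$ and $\rho$, and there by modules of bounded length. This lattice and the multiplier $\rho/\rho_0$ determine $\nu$ up to the $q^{O(H)}$ automorphisms of $\cB_{f^*}$. So a set $\cA'$ of at least $q^{d_1+\dots+d_{i-1}-O(d_i)}$ products $f$ share one triple.

Choose $f'\in\cA'$. For $f\in\cA'$, put
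\[
\gamma'_f=\gamma_{f\rho_0}\gamma_{f'\rho_0}^{-1}=\gamma_{f\rho}\gamma_{f'\rho}^{-1}.
\]
Up to a fixed twist at $\infty$, we have $L_f=L_{f\rho_0}+L_{f\rho}$. So $\gamma_f'$ is an isomorphism $f'\to f$. All the $\gamma'_f$ lie in one translate of $Y\cap Y\nu^{-1}$. This contradicts the case $i-1$.
\end{proof}

\section{Equidistribution}\label{Sequi}

\begin{theorem}\label{Tequi}
Suppose $p\ge5$ and $N\ge2$. Let $f$ be a uniformly random squarefree polynomial of degree $n$ with a given leading coefficient. For every form $\cE$, the probability that $\cB_f\cong\cE$ tends to $\mu(\cE)$ as $n\to\infty$.
\end{theorem}

\begin{proof}
Let $\phi$ be a function on forms with $|\phi|\le1$ and $\int\phi\,d\mu=0$. Set $\phi(\cB_f)=0$ when $f$ is not squarefree. Squarefree polynomials have proportion $1-1/q$. So it suffices to show that the mean of $\phi(\cB_f)$, over all $f$ of degree $n$ with the given leading coefficient, tends to $0$.

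\step{Step 1: extracting primes.} Let $I$ be the set of primes of even degree in one of the ranges \eqref{Escales}, or in the range $[\log^2n,\log^3n]$. In each case $\sum_{\pi\in I}1/|\pi|\to\infty$. Choose $\pi\in I$ with probability proportional to $1/|\pi|$, and multiply by a uniformly random cofactor to get a polynomial of a given degree at least $n/2$. The product has density proportional to its number of prime divisors in $I$. Divisibility by distinct primes of $I$ is pairwise independent, so the variance of this number is at most its mean. Hence the product is within $o(1)$ of uniform in total variation.

Doing this $D+2$ times, we may replace the random polynomial by
\[
f\pi\lambda,\qquad f=f_0\rho_1\cdots\rho_D.
\]
Given their degrees, the factors are independent and uniform. The degrees $d_i=\deg\rho_i$ and $d=d_{D+1}=\deg\pi$ satisfy \eqref{Escales}, and $l=\deg\lambda$ is even and lies in $[\log^2n,\log^3n]$. Fix these degrees. Each partial product of $f$ has density $O(n^{2D})$ relative to the uniform distribution. So by Corollary \ref{Cbalanced}, with probability $1-o(1)$, either $f_0$ is not squarefree, or $f$ is good and $f\pi\lambda$ is squarefree.

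Put $s=\lceil\log^2n\rceil$. We may average over $s$ independent choices $\lambda_1,\dots,\lambda_s$ of $\lambda$. With probability $1-o(1)$ they are distinct and prime to $f_0$. Fix such primes, with product $\Lambda$, and fix $f_0$. For $u$ squarefree and prime to $\Lambda$, define
\[
\Psi_u(\omega)=\frac1s\sum_{j=1}^s\phi(\omega\cB_{u\lambda_j}),\qquad\omega\in X.
\]
Fix $\epsilon>0$. Call $(f,\pi)$ \emph{bad} if $f$ is good, $\pi\nmid f$ and $|\Psi_{f\pi}(1)|>\epsilon$. It suffices to show that bad pairs have proportion at most $2\epsilon$ for large $n$, uniformly in these choices.

\step{Step 2: bad modifications are very rare.} Right translation by independent random elements $\kappa_j\in\cK_{\lambda_j}$ preserves $\vol$. For fixed $\omega$, the $j$-th term of $\Psi_u(\omega\kappa_1\cdots\kappa_s)$ depends only on $\kappa_j$. If $h(\omega\cB_u)+1\le cl$, its mean is at most $q^{-cl}$ in absolute value, by Proposition \ref{Phecke}. Hoeffding's inequality and \eqref{Etail} give
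\[
\vol\{|\Psi_u|>\epsilon\}\le2\exp(-\epsilon^2s/8)+O(q^{-cl}).
\]
This is smaller than any fixed power of $1/n$. Apply Proposition \ref{Phecke} to the indicator function of this set, with $u=f\pi$ and $\omega=1$. Since $H+\deg\Lambda=o(d)$, we get, for good $f$ and $\pi\nmid f$,
\begin{equation}\label{Erare}
{\rm Prob}_{\kappa\in\cK_\pi}\big(|\Psi_{f\pi}(\kappa)|>\epsilon\big)\le\eta:=n^{-2D-3}.
\end{equation}
By Lemma \ref{Lreduce}, this event depends only on $\theta(\kappa)$ modulo $\pi$.

\step{Step 3: few residue classes.} Suppose that bad pairs have proportion greater than $2\epsilon$. Then a proportion at least $\epsilon$ of the $f$ are bad for a proportion at least $\epsilon$ of the $\pi$. Call two good products equivalent if there is an isomorphism $\gamma:f'\to f$ with $\gamma L_{f'\Lambda}=L_{f\Lambda}$. By \eqref{Etail}, there are at most $q^{O(H+\deg\Lambda)}$ classes. So one class contains a set $\cA$ of at least $q^{d_1+\dots+d_D-d}$ of these $f$. Choose $f^*\in\cA$, and equivalences $\gamma_f:f^*\to f$ for $f\in\cA$.

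Fix $\pi\nmid f^*$. Suppose $f,f'\in\cA$ are prime to $\pi$ and $f/f'$ is a square modulo $\pi$. Then $\gamma_{f'}\gamma_f^{-1}=\{c_0\}\kappa$, with $c_0\in O_\pi^\times$ and $\kappa\in\cK_\pi$. Comparing stalks place by place shows that $\gamma_{f'}\gamma_f^{-1}$ carries $L_{f\pi\lambda_j}$ to $\kappa L_{f'\pi\lambda_j}$ for every $j$. Therefore
\[
\Psi_{f\pi}(1)=\Psi_{f'\pi}(\kappa).
\]
There are two square classes, and fewer than $q^d$ values of $c_0$ modulo $\pi$. By \eqref{Erare} and Lemma \ref{Lreduce}, the $\theta(\gamma_f)$ with $f\in\cA$ and $(f,\pi)$ bad lie in $O(\eta q^{dD})$ residue classes modulo $\pi$.

\step{Step 4: interpolation.} Fix a finite morphism $\Pi$ from $\bG$ onto affine $D$-space, given by polynomials with coefficients in $k[x]$. Put $T=\lfloor q^d/n^2\rfloor$. Consider polynomials $Q\in k[x,X_1,\dots,X_D]$ of degree less than $nT$ in $x$ and less than $T$ in each $X_i$. They form a $k$-space of dimension $nT^{D+1}\sim n^{-2D-1}q^{d(D+1)}$. Require that, for every prime $\pi\nmid f^*$ of degree $d$, the function $Q\circ\Pi$ vanish modulo $\pi$ on the residue classes of Step 3. There are at most $q^d/d$ primes, and each class imposes $d$ linear conditions over $k$. This makes $O(\eta q^{d(D+1)})$ conditions in all, so there is a solution $Q\ne0$.

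Let $f\in\cA$. As $\theta(\gamma_f)$ is small, the rational function $Q(\Pi\theta(\gamma_f))$ has degree $O(nT)=O(q^d/n)$. It vanishes at primes of total degree at least $\epsilon q^d/2-n$. So it is zero. Thus all the $\theta(\gamma_f)$ lie in the zero set of $Q\circ\Pi$, which has dimension less than $D$ and degree $O(q^d)$. This contradicts Proposition \ref{Pescape} with $i=D$.
\end{proof}

\section{Arithmetic applications}

\subsection{Hermitian presentations}

It remains to describe the cohomology of a $\mu$-random form.

\begin{proposition}\label{Pherm}
Let $\cE$ be a $\mu$-random form, conditioned on $\cE/\mm\cE\cong E_{\mathbf b}$, and put $a=\sum b_i$. Then $H^1(\cE)\cong\DD_N^a/\DD_N^a\Phi$, where $\Phi$ is a random Hermitian matrix with entries in $\mm$. If $r\ge1$ and $b_1\le p^{\lceil r/2\rceil}$, then $\Phi$ modulo $\mm^{r+1}$ is uniformly distributed among the Hermitian lifts of $\Phi$ modulo $\mm^r$.
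\end{proposition}

\begin{proof}
Write $\cE=\omega\cB$ and $E=\cE/\mm\cE$. Let $K_x=k((x))$, and use $\omega_x$ to identify $\cE(K_x)$ with $\cB(K_x)$. By \eqref{Efree}, $\cB(K_x)=P^+\oplus P^-$. Here $P^+=\cB(k[[x]])$, and $P^-$ is free on the monomials $x^j$ with $j<0$ and $p\nmid j$. Both are isotropic for the form \eqref{Eherm}. Write $u=u^++u^-$ accordingly.

The module $U=H^0(\PP^1\setminus\{0\},\cE)$ is free over $\DD_N$, with reduction $\bar U=H^0(\PP^1\setminus\{0\},E)$. It is isotropic by the residue theorem, and $H^1(\cE)=P^-/U^-$. Choose $w_1,\dots,w_a\in P^-$ lifting a basis of $H^1(E)$, in a way that depends only on $\bar U$, and let $Q$ be their span. The map $U\to P^-/Q$ is a surjection of free modules. So its kernel $U_0$ is free, with reduction $H^0(E)$, and $H^1(\cE)=Q/U_0^-$.

By Serre duality, $U_0$ has a basis $u_1,\dots,u_a$ with $\herm{u_s,w_t}=\delta_{st}$. Write $u_s^-=\sum_t\Phi_{st}w_t$. Then $\Phi$ has entries in $\mm$ and presents $H^1(\cE)$. It is Hermitian because
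\[
0=\herm{u_s,u_t}=\Phi_{ts}^*-\Phi_{st}.
\]

Right translation of $\omega$ by $\tau^{-1}$, with $\tau\in\cG^r(K_x)$, preserves the measure and replaces $U$ by $\tau U$. Let $\zeta\in Z^r(K_x)$ be the leading term of $\tau$. The new basis is $u_s'\in\tau(u_s+\mm^rU)$. So the new matrix $\Phi'$ satisfies
\[
\Phi_{st}-\Phi'_{st}=\herm{u_s',u_t}\equiv\herm{\zeta u_s,u_t}\pmod{\mm^{r+1}}.
\]
The right side depends only on $\zeta$ and $\bar U$, and $\bar U$ is unchanged. It is enough to show that every Hermitian matrix over $\mm^r/\mm^{r+1}$ arises in this way.

Such a matrix is $A+A^*$, where $A$ involves only monomials $F^iV^j$ with $i\ge j$ and $i+j=r$. For these $i$ we have $b_1\le p^i$. So a basis of $H^0(E)$ is linearly independent over $K_x^{p^i}$, and an element of $\cL_{ij}(K_x)$ can take arbitrary values on it. Choose $\zeta_0\in\bigoplus_{i\ge j}\cL_{ij}(K_x)$ with $\herm{\zeta_0u_s,u_t}=A_{st}$. Then $\zeta=\zeta_0-\zeta_0^*$ gives $A+A^*$.
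\end{proof}

Siegel's mass formula \cite{Harder} for $\Sp_{2m}$ on $\PP^1$ reads
\[
\sum_{\mathbf b}\frac{1}{|\Aut E_{\mathbf b}|}=\frac{1}{\delta_0\,|\Sp_{2m}(k)|},\qquad\delta_0=\prod_{i=1}^m(1-q^{1-2i}),
\]
where automorphisms are symplectic. Define
\begin{equation}\label{Edelta}
\delta_a=\delta_0\sum_{b_1+\dots+b_m=a}\frac{|\Sp_{2m}(k)|}{|\Aut E_{\mathbf b}|}.
\end{equation}

\begin{theorem}\label{Tmodule}
Suppose $p\ge5$, let $q$ be any power of $p$, and let $n\to\infty$.
\begin{enumerate}
\item[(a)] For every $N$, the distribution of $M_f/(F^N,V^N)M_f$ converges to a probability distribution.
\item[(b)] The $a$-number equals $a$ with limiting probability $\delta_a>0$, and $\delta_1=\delta_0(1-q^{1-p})/(q-1)$.
\item[(c)] Let $\Phi$ be a Haar random Hermitian $a\times a$ matrix with entries in $\mm$. If $a\le p$, the limit in {\rm(a)}, conditioned on $a$-number $a$, is the distribution of $\DD^a/\DD^a\Phi$ modulo $(F^N,V^N)$. If $a>p$, it is at most a constant multiple of that distribution, with a constant independent of $N$.
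\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $N\ge2$. By \eqref{EH1} and Theorem \ref{Tequi}, the limit in (a) is the distribution of $H^1(\cE)$ under $\mu$. The $a$-number is $h^1(E_{\mathbf b})=\sum b_i$, which gives \eqref{Edelta}. For $\mathbf b=(1,0,\dots,0)$, the group $\Aut E_{\mathbf b}$ has order $(q-1)q^{4m-1}|\Sp_{2m-2}(k)|$; this gives $\delta_1$.

If $a\le p$, then Proposition \ref{Pherm} applies for every $r\ge1$, so $\Phi$ is uniform. In general it applies for all $r\ge2a$. The density of $\Phi$ is then bounded by the number of Hermitian matrices modulo $\mm^{2a}$.
\end{proof}

\subsection{Torsion group schemes and Newton polygons}

\begin{application}\label{Atorsion}
For each $j\ge1$, the distribution of $M_f/p^jM_f$ converges to a probability distribution on finite $\DD$-modules. The same therefore holds for the local-local part of the $p^j$-torsion of the Jacobian of $C_f$, and for its Ekedahl--Oort type.
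\end{application}

\begin{proof}
Let $r=\dim M_f/VM_f$, so that $M_f$ has rank $2r$. If $\dim M_f/(F^N,V)M_f<N$, then this dimension equals $r$. For $\Phi$ as in Theorem \ref{Tmodule}(c), the reduction of $\Phi$ modulo $V$ is a Haar random matrix over the maximal ideal of the skew power series ring $k[[F]]$. Its cokernel is almost surely finite. Since $\sum\delta_a=1$, it follows that the limiting probability of $r\ge N$ tends to $0$ as $N\to\infty$.

Both $F$ and $V$ are nilpotent on $M_f/pM_f$, so $(F^{2rj},V^{2rj})M_f\subset p^jM_f$. For bounded $r$, the module $M_f/p^jM_f$ is thus determined by $M_f/(F^N,V^N)M_f$ with $N$ fixed. Now apply Theorem \ref{Tmodule}(a).
\end{proof}

\begin{theorem}\label{Tnewton}
Suppose $p\ge5$, and let $\xi$ be a symmetric Newton polygon of height $2r$ with no slope $0$ or $1$. The probability that $M_f$ has Newton polygon $\xi$ tends to a positive limit, and these limits sum to $1$. If $r\ge1$, the probability that $M_f$ has Newton polygon $\xi$ and $a$-number $1$ tends to
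\[
\delta_0\,(1-q^{1-p})\,(1-q^{-1})^{b(\xi)}\,q^{-c(\xi)}.
\]
\end{theorem}

\begin{proof}
If $M_f$ has rank $2r$ and $j>r\log_pq$, the characteristic polynomial of the $q$-Frobenius modulo $p^j$ determines the Newton polygon. By Application \ref{Atorsion}, the limits exist and sum to $1$. Positivity follows from $\delta_0>0$ and the displayed formula, which we now prove.

Given $a=1$, the limiting module is $\DD/\DD\Phi$, where
\[
\Phi=c_0+\sum_{s\ge1}(c_sF^s+V^sc_s).
\]
The coefficients $c_0\in pW$ and $c_s\in W$ are independent and Haar distributed. The rank is $2r$, where $r$ is the least $s$ for which $c_s$ is a unit. The Newton polygon of a cyclic Dieudonn\'e module is that of its relation (see \cite{Oort} and \cite[\S5]{LNV}). Here it is the lower convex hull of the points
\[
(r-s,\,v_p(c_s)),\qquad(r+s,\,s+v_p(c_s)),\qquad0\le s\le r.
\]
This hull is unchanged if $\Phi$ is multiplied by a unit, or altered modulo $(F^N,V^N)$ with $N>r$.

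So the polygon is $\xi$ exactly when $v_p(c_{r-i})\ge\xi(i)$ for $0\le i\le r$, with equality at the vertices. There are $b(\xi)+1$ vertices in this range, counting the origin. Since $c_0$ already lies in $pW$, the event has probability $q^{1-c(\xi)}(1-q^{-1})^{b(\xi)+1}$. Multiplying by $\delta_1$ gives the formula.
\end{proof}

\begin{application}\label{Aprime}
Suppose $p\ge5$, and let $\xi$ be any symmetric Newton polygon, of height $2r$. For every sufficiently large $g$, there is a smooth hyperelliptic curve of genus $g$ over $\ff_p$ whose Newton polygon is $\xi$ together with $g-r$ slopes $0$ and $g-r$ slopes $1$.
\end{application}

\begin{proof}
Remove the slopes $0$ and $1$ from $\xi$, and apply Theorem \ref{Tnewton} with $q=p$ and $n=2g+1$.
\end{proof}

\subsection{Open questions}\label{Squestions}

\begin{question}
What is the limiting distribution of $M_f$ when $p=3$?
\end{question}

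The hypothesis $p\ge5$ enters Proposition \ref{Phecke} and Steps 3--5 of Proposition \ref{Pdense}. For $p=3$, the weight $(p-1)e_1$ of $Z^1$ is a root, and the relevant group may be smaller than $\cG$.

\begin{question}
Does the $p$-part of the class group of $C_f$ have a limiting distribution for fixed $q$, and is it independent of $M_f$?
\end{question}

Our method uses that quadratic twisting of $\cB$ is generically trivialized by the scalar $\{\sqrt f\}$. Nothing similar holds for $\mathbb Z/p$ or $\mu_p$.

\begin{question}
For curves chosen uniformly from $\mathcal M_g(k)$, is the local-local Dieudonn\'e module, conditioned on any $a$-number, distributed in the limit like the cokernel of a Haar random Hermitian matrix over $\mm$?
\end{question}

\end{document}
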